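\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, enumitem}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\para}[1]{\par\medskip\noindent\textit{#1}\ }
\newcommand{\npara}[1]{\par\medskip\refstepcounter{equation}\noindent(\theequation)\ \textit{#1}\ }
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
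\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\tT}{{\widetilde{T}}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\hX}{\widehat{X}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}
\title{\textbf{The quantum GIT conjecture \\ for all monotone manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let a compact connected group $G$ act on a closed monotone symplectic manifold $X$, with the anticanonical moment map.
When the action on the zero level is free, we prove that $QH^*(X/\!/G)$ is the restriction of $QH^*_G(X)$ to a section of the Toda space.
For orbifold reductions we prove the additive statement. Higher Tor groups vanish in both cases. This removes the hypothesis of
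\emph{$G$-monotonicity} from the main theorem of Pomerleano and Teleman. We also identify the restrictions to all other central sections.
The proof is a Morse theory over the maximal torus, and it uses Floer complexes only on closed monotone manifolds, without equivariance.
\end{abstract}

\section*{Main Results}

\para{Basic case.}
Let $X$ be a closed monotone Hamiltonian $G$-manifold, with anticanonical moment map $\mu$. The \emph{quantum GIT conjecture}, which grew out
of Teleman's work \cite{telicm}, predicts an isomorphism of algebras
\begin{equation}\label{formal}
QH^*(X/\!/G)\;\cong\; QH^*_G(X)\otimes_{H_*^G(\Omega G)}H^*(BG)
\end{equation}
when $G$ acts freely on $\mu^{-1}(0)$, and an additive isomorphism when it acts locally freely. No higher Tor groups should appear.

Pomerleano and Teleman \cite[Theorem~1]{pt} obtain this when $X$ is \emph{$G$-monotone}. That condition keeps the fixed points $x$ of dominant
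co-weights $\xi$ away from the zero level, through the inequality $\langle\mu(x)|\xi\rangle>2\langle\rho|\xi\rangle$. It fails in basic non-abelian
examples, such as the action of $\mathrm{SO}(3)$ on an odd number of points of the sphere. They expect the conclusion to survive, and leave that question to later work.
Theorem~\ref{main} below proves the conjecture for every monotone $X$.

\para{A sign.}
If curves are counted with their complex orientations, the map $H_*^G(\Omega G)\to H^*(BG)$ in \eqref{formal} must carry the sign
$(-1)^{\langle 2\rho|\lambda\rangle}$ on the component $\lambda\in\pi_1G$. This sign is familiar from the abelian/non-abelian correspondence \cite{bck}.
It is trivial for tori and for simply connected groups. It is not displayed in \cite{pt}, where one may absorb it into the action of $\Omega G$.
Theorem~\ref{twisted} determines the tensor product for \emph{every} character of $\pi_1G$, and so covers either convention.

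\para{Quantum Martin formula.}
Let $T\subset G$ be a maximal torus, $\Delta$ the product of the positive roots, and $S_\lambda\in QH^*_T(X)$ the Seidel elements.
Then \eqref{formal} takes the explicit form
\[
QH^*(X/\!/G)\cong QH^*_G(X)\big/\big\{x:\ \Delta x \text{ lies in the ideal of } QH^*_T(X)\text{ generated by all } S_\lambda-(-1)^{\langle2\rho|\lambda\rangle}\big\}.
\]
Formulas of this kind appear in \cite{mar, gw, pt} when $X/\!/T$ is smooth. Here $X/\!/T$ may be singular.

\para{Method.}
The argument of \cite{pt} drives all $G$-equivariant Floer classes toward $\mu^{-1}(0)$ with the Hamiltonians $K\|\mu\|^2$.
Without $G$-monotonicity, some classes can stay behind. We instead express the right side of \eqref{formal} as the Weyl-invariant cohomology of $T$
with coefficients in a local system with fiber $QH^*_T(X)$. The fiber over $\exp\xi$ is filtered using the \emph{linear} Hamiltonian $\langle\mu|\xi\rangle$.
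The change in cohomology across a level of this filtration is computed locally on $T$, by classical topology. Its Weyl-invariant part sees only
the pairs $(g,x)$ with $gx=x$ and $\mu(x)=0$.

\para{Prior work.}
The action of $H_*^G(\Omega G)$ was constructed by Gonz\'alez, Mak and Pomerleano \cite{gmp}; see \cite{ccl} for an algebraic version.
We do not use the theorems of \cite{pt}, but we borrow three ideas from that paper: the \emph{monotone index} (compare \cite{bsv}),
the Cohen--Macaulay argument for the vanishing of Tor, and the use of the Lagrangian correspondence $\mu^{-1}(0)$ to compare products.
That correspondence is studied in \cite{ww, f, lll, xiao}. Seidel elements of circle actions were analyzed by McDuff and Tolman \cite{mt},
and the Floer filtrations of such actions by Ritter and \v{Z}ivanovi\'c \cite{rz}. Our Lemma~\ref{local} is a derived, non-abelian relative
of the description of the Kirwan kernel by Tolman and Weitsman \cite{tw}. Algebro-geometric counterparts of the conjecture are
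Woodward's quantum Kirwan map \cite{w} and Iritani's reduction conjecture \cite{i}.

\para{Floer techniques.}
The proof in \cite{pt} is an outline, whose equivariant Floer theory is deferred to a sequel. We avoid that theory by approximating
the Borel construction of $X$ by \emph{closed monotone} manifolds. Ordinary spectral invariants and the ordinary pearl complex of those manifolds then suffice.

\para{What remains open.}
For orbifold reductions our result is additive, as in \cite{pt}; we do not identify the expected deformation of the product. We treat neither
the Fukaya category version \cite[Conjecture~1]{pt} nor the non-monotone case, where \eqref{formal} needs correction.

\section{Background and Statements}\label{back}

Cohomology has complex coefficients unless stated otherwise. The group $G$ is compact and connected, with maximal torus $T$ of rank $r$, Weyl group $W$, and co-weight lattice
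$\Lambda=\ker(\exp:\frt\to T)$. The group $\tW=\Lambda\rtimes W$ acts on $\frt$ by affine maps. Put $P=H^*(BT)$, so that $H^*(BG)=P^W$.
A character of $\pi_1G$ is a character of $\Lambda$ which is trivial on the co-roots. It is $W$-invariant, and we extend it to $\tW$, trivially on $W$.
An example is
\[
\chi(\lambda)=(-1)^{\langle2\rho|\lambda\rangle},\qquad 2\rho=\text{the sum of the positive roots}.
\]

Call a closed connected Hamiltonian $G$-manifold $X$ \emph{anticanonical} if the equivariant class defined by $(\omega,\mu)$ is $c_1^G(TX)$.
Any monotone Hamiltonian $G$-manifold becomes anticanonical after scaling $\omega$ and adding a central constant to $\mu$.
Our signs are such that the moment map of $\mathrm U(1)$ on $\bC^n$ is $n-\pi|z|^2$. Thus $\mu$, at a $T$-fixed point, is the sum of the tangent weights.
We write
\[
\mu_\xi=\langle\mu|\xi\rangle,\qquad Z=\mu^{-1}(0),\qquad Y=X/\!/G=Z/G.
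\]

\npara{Classical cohomology.}\label{classical}
We use the following facts from \cite{ab,k}. The $P^W$-module $H^*_G(X)$ is finite and free, and $H^*_T(X)=H^*_G(X)\otimes_{P^W}P$.
The level $Z$ is connected or empty, and the \emph{Kirwan map} $H^*_G(X)\to H^*_G(Z)$ is onto. On any closed Hamiltonian $T$-manifold, each $\mu_\eta$ is a Morse--Bott
function, perfect for both ordinary and $T$-equivariant cohomology. In particular, the manifold and its fixed locus have the same total Betti number.

For $g\in T$, let $K_g$ be its centralizer in $G$, with identity component $K_g^0$. When $G$ acts locally freely on $Z$, the inertia stack $I(Y)$ is the
disjoint union of the $Z^g/K_g$ over $g\in T/W$. Finitely many of these are non-empty. The \emph{age} of a unitary operator with eigenvalues $e^{2\pi i a_j}$, $0\le a_j<1$, is $\sum a_j$.

\npara{Seidel elements and the Toda space.}\label{seidel}
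Quantum cohomology $QH^*$ is defined over $\bC[q^\pm]$, with $\deg q=2$ and curves weighted by $q^{c_1}$. We write $Q^+H^*$ for the version over $\bC[q]$.
The equivariant product counts holomorphic spheres in the fibers of $X$-bundles over finite-dimensional approximations to the classifying space.

For $\lambda\in\Lambda$, form the bundle $X(\lambda)=(X\times S^3)/\mathrm U(1)$ over $\bP^1$, using the action $t(x,z)=(\lambda(t)x,tz)$.
We say that its underlying principal bundle has \emph{degree} $\lambda$. Count its holomorphic sections, with weight $q^{c_1^{\mathrm{vert}}}$, and evaluate them at $\infty$.
This defines the Seidel element \cite{sei, ms}. The same count in families over $BT$ defines $S_\lambda\in QH^0_T(X)$ \cite{lj}.

Let $A=H_*^G(\Omega G)$ and $A_T=H_*^T(\Omega G)=A\otimes_{P^W}P$, with their Pontryagin products. We need two known results.
\begin{enumerate}[label=(\alph*)]\itemsep0ex
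\item For closed monotone $X$, there is a $W$-equivariant homomorphism of $P$-algebras $A_T\to QH^*_T(X)$ sending the class $[\lambda]$ of the
point $\lambda\in\Omega G$ to $S_\lambda$ \cite[\S1]{gmp}.\footnote{The opposite clutching convention amounts to composing with the inversion of loops.}
It makes $QH^*_G(X)$ an $A$-algebra.
\item The Toda space $\Spec A$ is a smooth affine variety of dimension $2r$ \cite[Theorem~2.12]{bfm}.
\end{enumerate}
A character $\theta$ of $\pi_1G=\pi_0\Omega G$ defines a homomorphism $\varepsilon_\theta:A\to H^*(BG)$, by pushing forward to a point with weight
$\theta$ on each component. These are the \emph{central sections} of the Toda space.

\npara{New results.}
Make $H^*(BG)$ an $A$-module through $\varepsilon_\chi$, and set
\[
QH^*_{LG}(X):=QH^*_G(X)\otimes_AH^*(BG).
\]
Part (i) below says that the derived tensor product gives the same answer.

\begin{maintheorem}\label{main}
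Let $X$ be a closed monotone Hamiltonian $G$-manifold with its anticanonical moment map. Assume that $G$ acts locally freely on $\mu^{-1}(0)$.
\begin{enumerate}[label=\textup{(\roman*)}]\itemsep0ex
\item $\Tor_i^A\big(QH^*_G(X),H^*(BG)\big)=0$ for $i>0$.
\item $QH^*_{LG}(X)\cong H^*\big(I(X/\!/G)\big)[q^\pm]$ as graded $\bC[q^\pm]$-modules.
\item If the action on $\mu^{-1}(0)$ is free, the correspondence $\mu^{-1}(0)$ yields a surjection of graded $\bC[q]$-algebras
$\kappa:Q^+H^*_G(X)\to Q^+H^*(X/\!/G)$. It reduces to the Kirwan map at $q=0$, and it induces an isomorphism of algebras
\[
QH^*_{LG}(X)\cong QH^*(X/\!/G).
\]
\item The kernel of $QH^*_G(X)\to QH^*_{LG}(X)$ consists of those $x$ for which $\Delta x$ lies in the ideal of $QH^*_T(X)$ generated by the
$S_\lambda-\chi(\lambda)$, $\lambda\in\Lambda$.
\end{enumerate}
\end{maintheorem}

Now let $\psi$ be any character of $\pi_1G$. In the free case, define $QH^*(Y;\psi)$ by giving each sphere in $Y$ an extra weight, the value of $\psi$ on the degree of
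the bundle $Z\to Y$ over it.

There is a matching twist of the inertia stack. For $g=\exp\xi$, the stabilizer of $\xi$ in $\tW$ is identified with $N_{K_g}(T)/T$; the element over $w$ has translation
part $\xi-w\xi$. The character $\psi_g(w)=\psi(\xi-w\xi)$ is trivial on the reflections of $K_g^0$, for which $\xi-w\xi$ is an integer multiple of a co-root.
It is therefore a character of $\pi_0K_g$. Put
\[
H^*(I(Y);\psi)=\bigoplus_{g\in T/W}\big(H^*(Z^g/K_g^0)\otimes\psi_g\big)^{\pi_0K_g}.
\]

\begin{maintheorem}\label{twisted}
Let $\theta=\chi\psi^{-1}$. Theorem~\ref{main} remains true with $\theta$ in place of $\chi$, if we use $H^*(I(Y);\psi)$ in \textup{(ii)} and the $\psi$-weighted
product on $Y$ in \textup{(iii)}.
\end{maintheorem}

\begin{remark}[Examples] {\ }
\begin{enumerate}[label=(\roman*)]\itemsep0ex
\item If $\mu^{-1}(0)$ is empty, the tensor product and all Tor groups vanish. This includes the flag varieties of $G$ and the $\mathrm{SU}(2)$-action on $\mathbb F_1$,
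which are singled out in \cite{pt} because all their $G$-equivariant cohomology is trapped.

\item Let $G=\mathrm{SO}(3)$ act on $X=(\bP^1)^n$, with $n\ge3$ odd. The action on $Z$ is free. Some fixed points have $\langle\mu|\alpha^\vee\rangle=2$, so $X$ is not $G$-monotone.
At $q=1$,
\[
QH^*_T(X)=\bC[\Delta,x_1^\pm,\dots,x_n^\pm]/(x_i-x_i^{-1}-\Delta),
\]
where $x_i^{\pm1}$ are the classes of the two poles in the $i$th factor, exchanged by $W$. The Seidel relation is $x_1\cdots x_n=-1$. It defines a finite reduced scheme, since $n$ is odd.
By Theorem~\ref{main}, $QH^*(Y)$ at $q=1$ is the algebra of functions on the $W$-orbits of solutions with $\Delta\ne0$; in particular, it is semisimple.
For $n=5$ there are seven orbits. On them, $c_1=\sum(x_i+x_i^{-1})$ takes the values $-3$ (five times) and $(5\pm5\sqrt5)/2$.
These are the known eigenvalues for $Y$, the quintic del Pezzo surface.

\item The sign $\chi$ matters even additively. For $\mathrm{SO}(3)$ acting on the Mukai--Umemura threefold, $Y$ is the classifying stack of the icosahedral group,
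and $H^*(I(Y))$ has dimension $5$. The unsigned section $\theta=1$ has $\psi=\chi$. It loses the class of involutions and gives rank $4$.
\end{enumerate}
\end{remark}

\npara{Contents of the paper.}
We prove Theorem~\ref{twisted}, of which Theorem~\ref{main} is the case $\psi=1$. Section~\ref{topology} reduces the tensor product to the torus, proving (iv),
and constructs the monotone Borel models. Section~\ref{floer} builds the filtrations. Section~\ref{proofs} proves (ii), (i) and (iii), in that order.

\section{Loop group actions and Borel models}\label{topology}

\npara{Reduction to the affine Weyl group.}
For an $A$-module $N$, put $N_T=N\otimes_{P^W}P=N\otimes_AA_T$. The group $\tW$ acts on $N_T$, with $\lambda$ multiplying by $[\lambda]$. The operator
\[
\partial=\Delta^{-1}\sum\nolimits_{w\in W}\det(w)\,w:\ P\longrightarrow P^W
\]
extends to $N_T\to N$, and identifies $N$ with the co-invariants $H_0(W;N_T\otimes\det)$. Let $\cJ\subset A_T$ be the ideal generated by the $[\lambda]-\theta(\lambda)$. It is $W$-stable.

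\begin{lemma}\label{abelian}
The kernel of $\varepsilon_\theta$ is $\partial\cJ$. Consequently, for every $A$-module $N$,
\[
N\otimes_{A,\varepsilon_\theta}P^W=N/\partial(\cJ N_T)=N/\{x:\Delta x\in\cJ N_T\}\cong H_0\big(\tW;N_T\otimes\theta^{-1}\!\det\big).
\]
\end{lemma}

\begin{proof}
The $P$-linear extension $A_T\to P$ of $\varepsilon_\theta$ is $W$-equivariant and kills $\cJ$, so $\varepsilon_\theta$ kills $\partial\cJ$.
As $\varepsilon_\theta$ is the identity on $P^W$, it remains to show that $P^W$ maps onto $A/\partial\cJ$. Equivalently, $P\cdot[0]$ must map onto
$H_0(\tW;A_T\otimes\theta^{-1}\det)$.

Let $s_i$ be the simple affine reflections, $\alpha_i$ the linear parts of the simple affine roots, and $\partial_i=\alpha_i^{-1}(1-s_i)$ the Demazure operators on $A_T$.
The Schubert classes span $A_T$ over $P$. Up to sign, they have the form $\partial_{i_1}\cdots\partial_{i_k}\,v[0]$, with $v\in\tW$ of length zero
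\cite[Ch.~XI]{kum}. The Leibniz rule $\partial_i(px)=\partial_i(p)x+s_i(p)\partial_ix$ lets us move polynomials to the right. So $A_T$ is spanned over $\bC$ by
elements
\[
\partial_{i_1}\cdots\partial_{i_k}\,v(p[0]),\qquad p\in P.
\]
If $k>0$, such an element is fixed by $s_{i_1}$, on which $\theta^{-1}\det$ is $-1$; it therefore vanishes in the co-invariants. If $k=0$, it is equivalent to a multiple of $p[0]$.
This proves the first claim.

The first equality follows because $\partial(\cJ N_T)=(\partial\cJ)N$. The second follows from $\partial(\Delta x)=|W|x$ and $\Delta\,\partial y=\sum\det(w)wy$.
The last isomorphism is induced by $\partial$.
\end{proof}

This proves part (iv) of the theorems. For part (ii), put
\[
M=QH^*_T(X)/(q-1).
\]
As a $\bZ/2$-graded vector space, $M$ is $H^*_T(X)$. We write $\deg m$ for the highest cohomological degree occurring in $m$. The $\tW$-module $M\otimes\theta^{-1}$
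defines a $W$-equivariant local system $M_\theta$ on $T=\frt/\Lambda$. Since $W$ acts on the orientation of $T$ by $\det$, Poincar\'e duality and Lemma~\ref{abelian} give
\begin{equation}\label{torus}
QH^*_{LG}(X)/(q-1)\cong H^r(T;M_\theta)^W .
\end{equation}

\npara{Monotone Borel models.}\label{borel}
Take a list $\sigma_1,\dots,\sigma_k$ of generators of $\Lambda$ and integers $n_1,\dots,n_k$, with minimum $n$. We assume that $W$ permutes the list, preserving the $n_i$. Put
\[
\tT=\mathrm U(1)^k,\qquad\bS=\prod S^{2n_i-1},\qquad B=\bS/\tT=\prod\bP^{n_i-1},
\]
and let $h_i\in H^2(B)$ be the hyperplane classes. The $\sigma_i$ define a surjection $\tT\to T$. For a $T$-space $V$, let $V_B=(V\times\bS)/\tT$, a bundle over $B$.
Choose a $W$-stable complement $U$ to $H^2(BT)$ in $H^2(B)$. The natural map
\[
\iota:\ H^*_\tT(V)=H^*_T(V)\otimes\Sym U\longrightarrow H^*(V_B)
\]
is an isomorphism in degrees below $2n-1$. The normalizer $N(T)$ acts on $X_B$, by its action on $X$ and by permuting the spheres. The map $\iota$ is $W$-equivariant, and $(X_B)^g=(X^g)_B$ for $g\in T$.

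\begin{lemma}\label{models}
Fix the $\sigma_i$, a degree $D$, and finitely many $\lambda\in\Lambda$. If $n$ is large, then $X_B$ is an anticanonical $T$-manifold. Its symplectic form is $N(T)$-invariant,
its moment map is induced by that of $X$, and:
\begin{enumerate}[label=\textup{(\roman*)}]\itemsep0ex
\item $\iota:Q^+H^*_T(X)\otimes\Sym U\to Q^+H^*(X_B)$ preserves products of total degree at most $D$;
\item for the given $\lambda$, the ordinary Seidel element of $X_B$ is $\iota(S_\lambda)$;
\item if $n_i=n$, the $n$th quantum power of $h_i$ in $X_B$ is $q^n\iota(S_{\sigma_i})$.
\end{enumerate}
\end{lemma}

\noindent
Part (iii) is a relation of Batyrev type \cite{bat}. It will let us detect Seidel elements through the ring structure alone.

\begin{proof}
Fix $C_0>\max_i\max_X|\mu_{\sigma_i}|$. For $\tau_i\ge C_0$, reduce $X\times\prod\bC^{n_i}$ by $\tT$ at the level $\pi|z_i|^2=\tau_i+\mu_{\sigma_i}$.
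This gives a symplectic form $\omega_\tau$ on $X_B$, in the class
\[
[\omega_\tau]=c_1(X_B)-\sum(n_i-\tau_i)h_i .
\]
The choice $\tau_i=n_i$ is monotone. It is anticanonical because the non-zero $T$-weights at the fixed points are those of $X$.

The Hopf connections split the tangent bundle of $X_B$. In this splitting, $\omega_\tau$ is the sum of $\omega$ and of the Fubini--Study forms scaled by the positive functions
$\tau_i+\mu_{\sigma_i}$. So a $T$-invariant compatible almost complex structure on $X$ induces one on $X_B$ which is compatible with every $\omega_\tau$.
We use small perturbations of it for which $X_B\to B$ remains holomorphic. These suffice for the transversality arguments of \cite[Ch.~3,~6,~8]{ms}:
the perturbations are arbitrary in the vertical directions, while in the homogeneous space $B$ all spheres are regular and evaluation at a point is a submersion.
Such a structure tames $\omega_\tau$ both for $\tau_i=n_i$ and for $\tau_i=C_0$. Hence a holomorphic sphere with degrees $d_i\ge0$ over $B$ has
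\begin{equation}\label{chern}
c_1\ \ge\ \sum(n_i-C_0)\,d_i .
\end{equation}

(i) When $2(n-C_0)>D$, only vertical spheres contribute in degrees at most $D$. Their count is the definition of the equivariant product.

(ii) The space $X_B(\lambda)$ is a bundle of the same kind over $B\times\bP^1$, for the list extended by $\lambda$. The same positivity shows that a section of non-zero degree over $B$ has
$c_1^{\mathrm{vert}}\ge n-\mathrm{const}>0$. It would contribute in cohomological degree $-2c_1^{\mathrm{vert}}<0$, so it contributes nothing. The remaining sections are those which define $\iota(S_\lambda)$.

(iii) Fix distinct $p_1,\dots,p_n\in\bC$. Let $H_1,\dots,H_n\subset X_B$ be the preimages of the coordinate hyperplanes in the $i$th factor of $B$. The value of the $n$th quantum power
of $h_i$ on a cycle $\gamma$ counts maps $u:\bP^1\to X_B$ with $u(p_j)\in H_j$ and $u(\infty)\in\gamma$ \cite[Ch.~11]{ms}. Here $\dim\gamma=2n-2c_1(u)$.

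The $H_j$ have no common point, so $d_i\ge1$. For $n>2C_0$, the estimate \eqref{chern} then forces $d_i=1$, all other $d_j=0$, and $\dim\gamma\le2C_0$.
We may therefore assume that $\gamma$ lies over the open set $B^\circ$ where the $i$th component is not a coordinate point. The projection of $u$ to $B$ is determined by its value $b\in B^\circ$ at $\infty$.
Indeed, if $b$ has $i$th component $[a_1:\dots:a_n]$, the $i$th component of the projection is the line
\[
z\longmapsto[\,a_1(z-p_1):\dots:a_n(z-p_n)\,],
\]
and the other components are constant. These lines are cut out transversally. They degenerate only when $[a]$ is a coordinate point, so the description also holds on the Gromov compactification.

We are thus counting holomorphic sections, evaluated at $\infty$, in the family of $X$-bundles pulled back by the resulting map $\bP^1\times B^\circ\to B$.
That map pulls $h_i$ back to $h_i+[\mathrm{pt}]$ and fixes the other $h_j$. The family is therefore $X(\sigma_i)_B$, restricted to $B^\circ$, and the count is the value of
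$\iota(S_{\sigma_i})$ on $\gamma$. Finally, $c_1(u)=c_1^{\mathrm{vert}}+n$, which accounts for the factor $q^n$.
\end{proof}

\section{Floer ingredients}\label{floer}

\npara{The monotone index.}
Let $V$ be an anticanonical $T$-manifold whose action extends to a symplectic action of $N(T)$. We have $V=X_B$ in mind. The group $\tW$ acts on $Q=QH^*(V)/(q-1)$, with
$\Lambda$ multiplying by the Seidel elements.

A capped orbit $(x,u)$ of a non-degenerate Hamiltonian $H$ has a Floer degree and an action $\cA=-\int u^*\omega-\int H\,dt$. The Floer differential raises both.
Because $[\omega]=c_1$, the monotone index
\[
\mathrm{mix}=\text{Floer degree}-2\cA
\]
does not depend on the cap. For $m\in Q$, let $\deg_Hm$ be the least $c$ such that $m$ is represented, under the PSS isomorphism, by a cocycle made of orbits with $\mathrm{mix}\le c$.
If $m$ lifts to a class of degree $k$ in $QH^*(V)$, then $\deg_Hm$ is $k$ minus twice the spectral invariant of that class. So $\deg_H$ extends continuously to all $H$ \cite[\S12.4]{ms}.

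Write $\deg_\xi$ for the case $H=\mu_\xi$. Its sublevel sets are $\bZ/2$-graded subspaces. We denote the graded pieces by $\gr^c_\xi Q$, $c\in\bR$, and the leading term of $m\neq0$ by $\bar m$.

\begin{proposition}\label{spectral}
Let $\xi\in\frt$ and $g=\exp\xi$.
\begin{enumerate}[label=\textup{(\alph*)}]\itemsep0ex
\item $\deg_0$ is the highest cohomological degree, and $|\deg_\xi m-\deg_{\xi'}m|\le2\max|\mu_{\xi-\xi'}|$.
\item $\deg_{v\xi}(vm)=\deg_\xi m$ for all $v\in\tW$.
\item $\deg_\xi(x*m)\le\deg_0x+\deg_\xi m$. There are parity-preserving isomorphisms
\[
\gr^c_\xi Q\cong H^{c-2\age}(V^g),
\]
linear over $H^*(V)$, where $\age$ is the locally constant age of $g$ on $TV$. Under them, $\tW$ acts through the geometric maps $w:V^g\to V^{wg}$.
\item For all $\eta$ in a neighborhood of $0$ which depends on $\xi$ but not on $m$,
\[
\deg_{\xi+\eta}m=\deg_\xi m+2\inf\big\{s:\ \bar m\text{ vanishes on }V^g\cap\{\mu_\eta\ge s\}\big\}.
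\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a), the inequality in (c), and the $W$-invariance in (b) are the normalization, continuity, product and invariance properties of spectral invariants.
A loop $\lambda$ identifies Floer complexes by $x(t)\mapsto\lambda(t)x(t)$, and induces multiplication by the Seidel element \cite{sei}, \cite[\S12.5]{ms}.
It shifts mix by a constant, which we may compute at a $T$-fixed point with weights $\nu_j$. There the degree changes by $-2\sum\nu_j(\lambda)$ and the action by
$-\mu_\lambda=-\sum\nu_j(\lambda)$. The constant is zero, which proves (b).

The rest is Morse--Bott localization, in the manner of \cite{sz,poz}. We give the argument, since we need its naturality.
The orbits of $\mu_\xi$ form the Morse--Bott manifold $V^g$. Each component contains a $T$-fixed point, so all these orbits are contractible.
At such a point, with the constant cap, the Morse--Bott degree is $-2\sum\lfloor\nu_j(\xi)\rfloor$ and the action is $-\sum\nu_j(\xi)$. So the component has $\mathrm{mix}=2\age$.

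Let $f$ be a $C^2$-small $g$-invariant function which is Morse--Smale on $V^g$, and put $H_t=\mu_\xi+f\circ\exp(-t\xi)$. The orbits of $H$ correspond to the critical points $p$ of $f|_{V^g}$, with
\begin{equation}\label{mix}
\mathrm{mix}(p)=2\age+\operatorname{ind}(-f,p)+2f(p).
\end{equation}
The unperturbed actions form a discrete set, and for small $f$ they filter the Floer complex of $H$. The associated graded differential counts trajectories of energy at most $2\max|f|$.

Choose an $N(T)$-invariant compatible $J$, and undo the rotation by $\exp(t\xi)$. Trajectories become solutions of the $t$-independent Floer equation for $(f,J)$, with $u(s,t+1)=g^{-1}u(s,t)$.
If the energy and $f$ are small, the mean value inequality makes $du$ uniformly small. The field $\zeta=\partial_tu$ solves the linearized equation, so
$|\nabla_s\zeta+J\nabla_t\zeta|\le\epsilon|\zeta|$ with $\epsilon$ small. In a chart where $g$ is linear, the $g$-invariant part of $\zeta$ is the derivative of a periodic function, and has mean zero.
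Hence $\|\zeta\|\le\mathrm{const}\cdot\|\nabla_t\zeta\|$ in $L^2$. On the other hand, integration by parts gives $\|\nabla\zeta\|^2\le O(\epsilon)(\|\zeta\|^2+\|\nabla\zeta\|^2)$.
So $\zeta=0$, and $u$ is a gradient line in $V^g$.

Along such a line, the linearized operator is the sum of the Morse operator of $V^g$ and an operator on the non-zero Fourier modes. By the same estimate, the latter is invertible, and remains
so while we deform it to its complex-linear part. These trajectories are therefore regular, and their count survives a small generic perturbation of $J$.
Moreover, the orientation line of an orbit is its Morse orientation line tensored with the determinant of a complex-linear operator on the cap, which is canonically oriented.
The deformation just described shows that the signs agree with those of Morse theory. So the associated graded complex is the Morse complex of $-f$ on $V^g$, with untwisted coefficients.

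The argument applies to trajectories of any index, and to $s$-dependent $f$. Thus the quantum cap product and the continuation maps between different $f$ reduce to their Morse counterparts on the graded complex.
Changing $\xi$ by $\lambda$ leaves the twisted equation unchanged, and $N(T)$ transports all the data. Now $V^g$ and $V$ have the same total Betti number, since they share the
fixed locus $V^T$. The spectral sequence of the filtration therefore collapses at $E_1$. Letting $f\to0$ shows that the induced filtration on $Q$ is that of $\deg_\xi$. This proves (c).

By the collapse, the leading parts of the cocycles which represent $m$ at level $\deg_\xi m$ are exactly the Morse cocycles which represent $\bar m$. By \eqref{mix}, the difference
$\deg_Hm-\deg_\xi m$ is twice the least $s$ for which one of these Morse cocycles is supported in $\{f\le s\}$. This is the infimum of those $s$ for which $\bar m$ vanishes on $V^g\cap\{f\ge s\}$.
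Letting $f\to\mu_\eta$ proves (d).
\end{proof}

\npara{Equivariant filtrations.}
Let $V$ now be any closed Hamiltonian $T$-manifold. For $y\in H^*_T(V)$, put
\[
\ell(y,\eta)=\max\{\mu_\eta(F):\ F\text{ a component of }V^T\text{ with }y|_F\neq0\},\qquad\ell(0,\eta)=-\infty .
\]
By equivariant perfection of $\mu_\eta$, the $P$-modules $H^*_T(V,\{\mu_\eta\ge s\})$ and $H^*_T(\{\mu_\eta\ge s\})$ are free, and $H^*_T(V)$ is an extension of the second by the first.
The localization theorem then gives
\begin{equation}\label{level}
\{y:\ \ell(y,\eta)<s\}=\{y:\ y\text{ vanishes on }\{\mu_\eta\ge s\}\}=H^*_T(V,\{\mu_\eta\ge s\}).
\end{equation}

We transfer Proposition~\ref{spectral} to $M$, up to an arbitrary cutoff. Fix a $W$-invariant open ball $\Xi\subset\frt$ about $0$ whose $\Lambda$-translates cover $\frt$,
and put $C=2\sup_{\xi\in\Xi}\max_X|\mu_\xi|$.

\begin{lemma}\label{filtration}
For each $D>0$ there are functions $\deg^D_\xi:M\to[-\infty,D]$, $\xi\in\frt$, whose sublevel sets are $\bZ/2$-graded subspaces. They are Lipschitz in $\xi$, uniformly in $m\ne0$, and satisfy:
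\begin{enumerate}[label=\textup{(\alph*)}]\itemsep0ex
\item $|\deg^D_\xi m-\min(\deg m,D)|\le C$ for $\xi\in\Xi$;
\item $\deg^D_{v\xi}(vm)=\deg^D_\xi m$ for $v\in\tW$;
\item $\gr^c_\xi M\cong H_T^{c-2\age}(X^g)$ for $c<D$, preserving parity, with $\tW$ acting through $W$;
\item $\deg^D_{\xi+\eta}m=\deg^D_\xi m+2\ell(\bar m,\eta)$ whenever $\deg^D_\xi m<D$, for all $\eta$ in a neighborhood of $0$ independent of $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $D_1=D+2C$ and $\tM=M\otimes\Sym U$, and apply Proposition~\ref{spectral} to a Borel model $X_B$ with $n$ very large.
For $\xi\in\Xi$, classes with $\deg_\xi<D_1$ have cohomological degree below $D_1+C$. In that range $\iota$ is an isomorphism. So we can transport the sublevel sets below $D_1$ to $\tM$,
and give all other elements the value $D_1$.

Only finitely many $v\in\tW$ move a point of $\Xi$ into $\Xi$. By Lemma~\ref{models}.i and ii, $\iota$ commutes with these $v$ in our range of degrees. The functions therefore
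extend uniquely to a $\tW$-invariant family over $\frt$. By Proposition~\ref{spectral} and \eqref{level}, this family has the analogues of (a)--(d) with cutoff $D_1$.
Its graded pieces are those of $H^*_T(X^g)\otimes\Sym U$, compatibly with multiplication by $U$.

On $M=\tM/U\tM$, take the minimum over all lifts, and truncate at $D$. The Lipschitz bound, (a) and (b) are inherited. For (c) we may assume that $\xi\in\Xi$, and we must show that
$\gr_\xi(U\tM)=U\gr_\xi\tM$ below $D$. Let $u_i$ be a basis of $U$, and let $m=\sum u_im_i$ have $\deg_\xi m=c<D$. We can choose the $m_i$ of cohomological degree at most $c+C-2$,
so that $\deg_\xi m_i+2<D_1$. If $\max\deg_\xi m_i+2>c$, the leading terms at that maximal level satisfy a relation $\sum u_i\bar m_i=0$. The $u_i$ form a regular sequence on $H^*_T(X^g)\otimes\Sym U$, so
this is a Koszul relation. Lifting it and subtracting lowers the maximum without changing $m$. After finitely many steps all $\deg_\xi m_i\le c-2$, as required.

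For (d), when $\eta$ is small, only the lifts of $m$ with least $\deg_\xi$ matter. Their leading terms are all the lifts of $\bar m$ to $H^*_T(X^g)\otimes\Sym U$ at that level.
The least value of $\ell(-,\eta)$ among these is attained by $\bar m\otimes1$.
\end{proof}

\section{Proofs of Theorems 1 and 2}\label{proofs}

\npara{The local calculation.}
Let $K$ be a compact Lie group, possibly disconnected, whose identity component $K^0$ has maximal torus $T$ and Weyl group $W_0$. Let $V$ be a closed Hamiltonian $K$-manifold,
possibly disconnected, with zero level $Z_V$. Define a subsheaf $\cG^j$ of the constant sheaf $H^j_T(V)$ on $\frt$ by its stalks
\[
\cG^j_\eta=\{y\in H^j_T(V):\ \ell(y,\eta)<1\}.
\]
It is equivariant under $N_K(T)/T$, which is an extension of $\pi_0K$ by $W_0$. The next lemma takes the place of the index estimate in \cite{pt}. It assumes nothing about the zero level of the $T$-moment map.

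\begin{lemma}\label{local}
If $K$ acts locally freely on $Z_V$, then $H^i(\frt;\cG^j)^{W_0}=0$ for $i\ne r$, and
\[
H^r(\frt;\cG^j)^{W_0}\cong H^{\,j+r-\dim K}(Z_V/K^0)\otimes\det\frk
\]
as representations of $\pi_0K$.
\end{lemma}

\begin{proof}
\emph{Step 1: a spectral sequence.} By \eqref{level} and proper base change, the Leray spectral sequence for the projection to $\frt$ reads
\[
H^i(\frt;\cG^j)\ \Longrightarrow\ H^{i+j}_T\big(V\times\frt,\ \{(x,\eta):\mu_\eta(x)\ge1\}\big).
\]
Let $N_0$ be the normalizer of $T$ in $K^0$. The proper map $K^0\times_{N_0}\frt\to\frk$ has as its fiber over $\eta$ the variety of maximal tori in the centralizer of $\eta$, which is
rationally acyclic. So the $W_0$-invariants of the abutment are
\[
H^*_{K^0}\big(V\times\frk,\{\mu_\eta(x)\ge1\}\big)\cong H^*_{K^0}(V,V\setminus Z_V)\cong H^{*-\dim K}(Z_V/K^0)\otimes\det\frk .
\]
The first isomorphism holds because $\{\mu_\eta(x)\ge1\}$ is a bundle of half-spaces over $V\setminus Z_V$. The second is the Thom isomorphism, the normal bundle of $Z_V$ being $\frk^*$.
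All these maps respect $\pi_0K$. It thus suffices to prove the vanishing for $i\neq r$. We use induction on $r$; the case $r=0$ is trivial.

\emph{Step 2: a complex of free modules.} The sheaf $\cG=\bigoplus_j\cG^j$ is constant on the faces of the arrangement of hyperplanes $\{\eta:\mu_\eta(F)=1\}$, where $F$ runs over the components of $V^T$.
Its cohomology $E^i(V)=\bigoplus_jH^i(\frt;\cG^j)$ is computed by the complex whose $i$th term is the sum of the stalks $\cG_{\varphi_i}$ over chains of faces $\varphi_0<\dots<\varphi_i$.
By \eqref{level}, this is a complex of finite free graded $P$-modules, in degrees $0$ to $r$. Its $W_0$-invariants form a complex $\mathscr C^\bullet$ of finite free graded $P^{W_0}$-modules.

\emph{Step 3: the cohomology of $\mathscr C^\bullet$ has finite length.} Let $0\ne a\in\frt_\bC=\Spec P$, and let $T'$ be the smallest subtorus with $a\in\frt'_\bC$.
Its centralizer $K'$ in $K^0$ is connected, and the Weyl group $W'$ of $K'$ is the stabilizer of $a$ in $W_0$. The completion of $E^i(V)^{W_0}$ at the image of $a$ is the $W'$-invariant part of the completion of $E^i(V)$ at $a$.
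By the localization theorem, applied to the stalks, $E^i(V)\to E^i(V^{T'})$ is an isomorphism at $a$. So it suffices to show that $E^i(V')^{W'}=0$ for each component $V'$ of $V^{T'}$.
The restriction of $\mu$ to $\frt'$ is constant on $V'$, and there are two cases.

Suppose that the constant is non-zero. Choose $\eta_0\in\frt'$ with $\mu_{\eta_0}=1$ on $V'$, so that $\ell(y,\eta+t\eta_0)=\ell(y,\eta)+t$. On a long closed segment parallel to $\eta_0$, the sheaf $\cG^j$ of $V'$
is then a sum of constant sheaves on half-open intervals, extended by zero. These have no cohomology. Since $\frt$ is exhausted by compact boxes fibered in such segments, $E^i(V')=0$.

Suppose that the constant is zero. Then $V'$ is a Hamiltonian $K'/T'$-manifold. Its zero level is $V'\cap Z_V$, because $\mu(V')\subset(\frk')^*$. This level is empty, by local freeness.
The sheaf $\cG$ of $V'$ is pulled back from the corresponding sheaf on $\frt/\frt'$, tensored with $H^*(BT')$, on which $W'$ acts trivially. The lemma for $K'/T'$, which has smaller rank, gives $E^i(V')^{W'}=0$ for all $i$.

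\emph{Step 4: depth.} Let $i$ be the first degree in which $\mathscr C^\bullet$ has cohomology. The module $\mathscr C^i/d\mathscr C^{i-1}$ has a free resolution of length at most $i$. It contains a non-zero submodule of finite length, so
it has depth zero. Since $P^{W_0}$ is a polynomial ring in $r$ variables, the Auslander--Buchsbaum formula gives $i\ge r$.
\end{proof}

The factor $\det\frk$ explains the sign $\chi$.

\begin{lemma}\label{sign}
For $g=\exp\xi$ and $K=K_g$, the characters $\chi_g$ and $\det\frk$ of $\pi_0K$ are equal.
\end{lemma}

\begin{proof}
Let $w\in N_K(T)/T$, and let $e$ be the number of positive roots $\alpha$ with $\alpha(\xi)\notin\bZ$ and $w^{-1}\alpha<0$. A lift of $w$ has determinant $1$ on $\frg$. It permutes the
root planes in $\frg/\frk$, reversing the orientation of $e$ of them. So its determinant on $\frk$ is $(-1)^e$. On the other hand, each $\alpha(\xi-w\xi)$ is an integer, so
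\[
\langle2\rho\,|\,\xi-w\xi\rangle=\sum_{\alpha>0}\Big(\lfloor\alpha(\xi)\rfloor-\lfloor(w^{-1}\alpha)(\xi)\rfloor\Big).
\]
This is congruent to $e$ modulo $2$, because $\lfloor-x\rfloor-\lfloor x\rfloor$ is odd exactly when $x\notin\bZ$.
\end{proof}

\npara{The additive statement.}\label{additive}
We prove part (ii). Fix a cutoff $D$. The subspaces $\{m:\deg^D_\xi m<c\}$ are the stalks of a $\tW$-invariant subsheaf of the constant sheaf $M$ on $\frt\times(-\infty,D)$.
After twisting by $\theta^{-1}$, it descends to a $W$-equivariant sheaf $\cF^D$ on $T\times(-\infty,D)$. Let $\cF^D_c\subset M_\theta$ be its restriction to level $c$, and put
\[
\cH^i(c)=H^i(T;\cF^D_c)^W .
\]
These groups vanish for $c\le0$, by Lemma~\ref{filtration}.c.

Lemma~\ref{filtration} describes $\cF^D$ near any point $(\xi,c)$. It contains the constant subsheaf generated by its stalk at that point. The quotient has stalk
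\begin{equation}\label{cone}
\big\{y\in H_T^{c-2\age}(X^g):\ \ell(y,\eta)<s\big\}\otimes\theta^{-1}\qquad\text{at }(\xi+\eta,\,c+2s).
\end{equation}
In particular, $\cF^D$ is constructible for a piecewise linear stratification. Its direct image on $(-\infty,D)$ is then constructible \cite[Ch.~VIII]{ks}, so $\cH^*(c)$ is locally constant
outside a discrete set of levels. Since $\cF^D_c$ is the union of the $\cF^D_{c-\epsilon}$ and $T$ is compact, $\cH^*(c-\epsilon)=\cH^*(c)$ for small $\epsilon>0$.

To cross the level $c$, let $\jmath$ be the inclusion of $T\times(c,D)$, and let $\Phi_c$ be the cone of the map $\cF^D_c\to(R\jmath_*\jmath^*\cF^D)|_{T\times\{c\}}$.
Proper base change gives, for small $\epsilon$, an exact sequence
\begin{equation}\label{les}
\cdots\to\cH^i(c)\to\cH^i(c+\epsilon)\to H^i(T;\Phi_c)^W\to\cH^{i+1}(c)\to\cdots
\end{equation}
The sheaf \eqref{cone} is invariant under scaling $(\eta,s)$, and its stalk at the origin is zero. So the stalk of $\Phi_c$ at $g$ is the cohomology of \eqref{cone} on the slice $s=1$.
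This is $R\Gamma(\frt;\cG^{c-2\age})\otimes\theta^{-1}$, where $\cG$ is formed for the $K_g$-manifold $X^g$.

Since $\mu(X^g)\subset\frk_g^*$, the zero level of $X^g$ is $Z^g$, and Lemma~\ref{local} applies. Push $\Phi_c$ forward to $T/W$ and take $W$-invariants.
As $\theta^{-1}=\chi\psi$, Lemmas~\ref{local} and~\ref{sign} show that the stalk at the class of $g$ is concentrated in degree $r$, where it equals
\[
\big(H^{\,c-2\age+r-\dim K_g}(Z^g/K_g^0)\otimes\psi_g\big)^{\pi_0K_g}.
\]
Only finitely many stalks are non-zero. Hence $H^*(T;\Phi_c)^W$ is their sum, placed in degree $r$.

By induction on the level, \eqref{les} shows that $\cH^i(c)=0$ for $i\ne r$, and it reduces to short exact sequences for $i=r$. Each homogeneous summand of $H^*(I(Y);\psi)$ is added exactly once.
Since $TX|_Z=TY\oplus\frg_\bC$, the age on $X$ exceeds that on $Y$ by $\frac12\dim G/K_g$. A class therefore appears at its Chen--Ruan degree plus $\dim G/T$, and this level is at most $\dim X$.
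Put $c_0=\dim X+1$. For $c_0\le c<D$, the inclusions induce isomorphisms
\begin{equation}\label{stable}
\cH^r(c)\cong\cH^r(c_0)\cong H^*(I(Y);\psi)
\end{equation}
of $\bZ/2$-graded spaces, the last one after splitting the filtration.

It remains to remove the cutoff. Fix $D>c_0+6C$, and let $D'>D$. By Lemma~\ref{filtration}.a and b,
\[
\cF^D_{c_0}\subset\cF^{D'}_{c_0+2C}\subset\cF^D_{c_0+4C}\subset\cF^{D'}_{c_0+6C}.
\]
By \eqref{stable}, both two-step inclusions induce isomorphisms on $H^*(T;-)^W$. Hence so do all three inclusions, and so does $\cF^D_{c_0}\subset\cF^{D'}_{D'/2}$ for large $D'$.
Along a rapidly increasing sequence of $D'$, the sheaves $\cF^{D'}_{D'/2}$ increase and exhaust $M_\theta$, again by Lemma~\ref{filtration}.a. Cohomology on $T$ commutes with this union. Therefore
\[
H^r(T;M_\theta)^W\cong H^*(I(Y);\psi).
\]
A graded $\bC[q^\pm]$-module is determined by its $\bZ/2$-graded fiber at $q=1$, so \eqref{torus} gives (ii).\qed

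\npara{Formality.}
Part (i) follows by the argument of \cite{pt}. The Tor groups are graded $\bC[q^\pm]$-modules, so we may set $q=1$. The $A$-module $N=QH^*_G(X)/(q-1)$ is finite and free over $P^W$.
It is therefore Cohen--Macaulay of dimension $r$ at each closed point of its support. By \S\ref{seidel}.b, the section $\varepsilon_\theta$ is cut out locally by a regular sequence of $r$ functions.
By part (ii), the quotient of $N$ by these functions has finite length. They are thus a system of parameters for $N$, hence an $N$-regular sequence. The Koszul complex
which computes Tor has no higher homology.\qed

\npara{Multiplication.}\label{mult}
Assume now that $G$ acts freely on $Z$. If $Z$ is empty, part (iii) follows from (ii), so assume that it is not. We use the pearl complex of Biran and Cornea \cite{bc1}, with the orientations
of \cite[Appendix~A]{bc2} and \cite[Ch.~8]{fooo}. Relative spin structures, $B$-fields and symmetries are discussed in \cite{sm}.

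\begin{theorem}[Biran--Cornea]\label{pearl}
Let $L$ be a closed, connected, oriented, monotone Lagrangian in a closed symplectic manifold $\hX$. Fix a relative spin structure with background class $b\in H^2(\hX;\bZ/2)$,
and a $B$-field $\beta\in H^2(\hX,L;\bC^\times)$. There is a complex of finite free graded $\bC[q]$-modules which reduces at $q=0$ to a Morse complex of $L$.
Its cohomology $Q^+H^*(L)$ is a unital algebra, and there is a homomorphism of graded $\bC[q]$-algebras
\[
\mathcal{CO}:\ Q^+H^*\big(\hX;(-1)^b\beta\big)\longrightarrow Q^+H^*(L)
\]
whose composite with $Q^+H^*(L)\to H^*(L)$ is classical restriction. On the left, spheres carry the extra weight $(-1)^b\beta$. The construction is natural for symplectomorphisms which preserve the data.
\end{theorem}

\begin{proof}[Proof of part \textup{(iii)}]
\emph{Step 1: choices.} Fix a finite $W$-stable set $\Sigma$ of generators of $\Lambda$, and an integer $e\ge0$ with $q^eS_\sigma\in Q^+H^*_T(X)$ for all $\sigma\in\Sigma$.
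Choose a finite presentation of the graded-commutative $\bC[q]$-algebra $Q^+H^*_G(X)$. Let $D$ exceed $2e+\deg\Delta$ and the degrees of all its generators and relations.
Take the Borel model whose list consists of \emph{two} copies of $\Sigma$, with
\[
B=B'\times B'',\qquad B'=(\bP^{n-1})^\Sigma,\qquad B''=(\bP^{n''-1})^\Sigma,\qquad n''\gg n\gg D .
\]

\emph{Step 2: the Lagrangian.} Give $B$ the form in the class $c_1(B)$. We also have $[\omega_Y]=c_1(Y)$, since $c_1(\frg_\bC)=0$. The Borel model of the moment correspondence,
\[
L=Z_B\ \subset\ \hX=X_B\times(Y\times B)^-,
\]
is a connected $N(T)$-invariant Lagrangian. The minus sign reverses the symplectic form.

The maps $L\to Z/T\to Y$ have simply connected fibers. So $H^1(\hX)\to H^1(L)$ is onto, and
\begin{equation}\label{inject}
H^2(\hX,L)\longrightarrow H^2(\hX)\quad\text{is injective, with any coefficients.}
\end{equation}
The Maslov class and twice the area class have the same image in $H^2(\hX;\bR)$. They are therefore equal, and $L$ is monotone.

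The vertical tangent bundle of $L\to Y\times B$ is associated with the $T$-module $\frg$. It is the sum of a trivial bundle and the line bundles of the positive roots. So $L$ is oriented, and $w_2(L)$ is the restriction of
the $W$-invariant class
\[
b=c_1(Y\times B)+\sum\langle2\rho|\sigma_i\rangle h_i\quad\in H^2(Y\times B;\bZ/2).
\]
By \eqref{inject}, there is a unique relative spin structure with this background class, and it is $N(T)$-invariant.

The character $\psi$ defines classes $\psi_Y$ and $\psi_B$ in $H^2(Y\times B;\bC^\times)$, through the degrees of the $G$-bundles over $Y$ and $B$. These two bundles are isomorphic over $L$.
So $\psi_Y^{-1}\psi_B$ lifts to a $B$-field $\beta$, which is again unique and invariant.

\emph{Step 3: the ambient ring.} Reversing the symplectic form of a manifold conjugates its holomorphic spheres. This negates their homology classes and multiplies their contributions to the product by $(-1)^{c_1}$.
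The first term of $b$ cancels that sign, and the second contributes $\chi$. By the K\"unneth formula, the source of $\mathcal{CO}$ is the tensor product over $\bC[q]$
\begin{equation}\label{ambient}
Q^+H^*(X_B)\ \otimes\ Q^+H^*(Y;\psi)\ \otimes\ \bC[q,h_i]\big/\big(h_i^{n_i}-\theta(\sigma_i)\,q^{n_i}\big).
\end{equation}
Let $R$ be the image of $\mathcal{CO}$. By naturality, the action of $W$ on \eqref{ambient} descends to $R$. It is trivial on the middle factor.

In degrees far below $2n''$, we may treat the spheres over $B''$ as contractible. The two copies of $\mathrm U(1)^\Sigma$ act on $Z$ through their product. So in these degrees
\[
H^*(L)=H^*(B')\otimes H^*_{\mathrm U(1)^\Sigma}(Z).
\]
By Kirwan surjectivity, $H^j(\hX)\to H^j(L)$ is onto for $j\le2n+1$. Consider the exact sequence
\[
\cdots\to Q^+H^{j-2}(L)\xrightarrow{\,q\,}Q^+H^j(L)\to H^j(L)\to Q^+H^{j-1}(L)\xrightarrow{\,q\,}\cdots
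\]
Its connecting maps vanish for those $j$. By induction on the degree, in degrees at most $2n$ we find that $R=Q^+H^*(L)$, that multiplication by $q$ is injective, and that $R/qR=H^*(L)$.

\emph{Step 4: the Seidel relations.} Let $\phi=\mathcal{CO}\circ\iota:Q^+H^*_T(X)\to R$. It is $\bC[q]$-linear and $W$-equivariant. By Lemma~\ref{models}.i, it is multiplicative in degrees at most $D$.

For $\sigma\in\Sigma$, let $h\in R$ be the hyperplane class of the corresponding factor of $B'$, taken from the last factor in \eqref{ambient}. The same class, taken from $X_B$, has the same restriction to $L$.
Its image in $R$ is thus $h+cq$, for some $c\in\bC$. Lemma~\ref{models}.iii and \eqref{ambient} give
\[
(h+cq)^n=q^{n-e}\phi(q^eS_\sigma),\qquad h^n=\theta(\sigma)q^n .
\]
Reduce modulo $q^2$ and cancel one $q$. This yields $nc\,h^{n-1}=0$ in $H^*(L)$. But $h^{n-1}\ne0$ in $H^*(B')\subset H^*(L)$, so $c=0$. Cancelling $q^{n-e}$, we obtain
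\begin{equation}\label{relation}
\phi(q^eS_\sigma)=\theta(\sigma)\,q^e\qquad\text{for all }\sigma\in\Sigma .
\end{equation}

\emph{Step 5: the map $\kappa$.} Let $U\subset H^2(B)$ be the complement chosen in \S\ref{borel}, acting through the last factor of \eqref{ambient}, and put $\bar R=R/UR$.
The following statements hold in degrees at most $D$. There $R/qR=H^*_T(Z)\otimes\Sym U$, so $R$ is free over $\bC[q]\otimes\Sym U$. Hence $\bar R$ is free over $\bC[q]$, with
\[
\bar R/q\bar R=H^*_T(Z)=H^*(Y)\otimes_{P^W}P .
\]
The $W$-invariants of this quotient are $H^*(Y)$, and multiplication by $\Delta$ is injective on them. It follows that $Q^+H^*(Y;\psi)\to\bar R^W$ is an isomorphism, and that multiplication by $\phi(\Delta)$ is injective on $\bar R^W$.

The map $\phi$ takes $Q^+H^*_G(X)$ into $\bar R^W$. We thus obtain a multiplicative, $\bC[q]$-linear map
\[
\kappa:\ Q^+H^*_G(X)\longrightarrow\bar R^W\cong Q^+H^*(Y;\psi)
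\]
in degrees at most $D$. By the choice of $D$, it extends uniquely to a homomorphism of algebras in all degrees. It reduces to the Kirwan map at $q=0$, and is therefore onto.

\emph{Step 6: the kernel.} By Lemma~\ref{abelian}, the kernel of $QH^*_G(X)\to QH^*_{LG}(X)$ is generated by the elements
\[
x=\partial\big((q^eS_\sigma-\theta(\sigma)q^e)\,p\big),
\]
where $\sigma\in\Sigma$ and $p$ runs over a homogeneous basis of $P$ over $P^W$. Since $\deg p\le\deg\Delta$, the identity
\[
\Delta x=\sum\nolimits_w\det(w)\,\big(q^eS_{w\sigma}-\theta(w\sigma)q^e\big)\,w(p)
\]
has degree at most $D$. Applying $\phi$ and \eqref{relation} gives $\phi(\Delta)\phi(x)=0$, so $\kappa(x)=0$ by Step~5. Thus $\kappa$ induces a surjection of algebras $QH^*_{LG}(X)\to QH^*(Y;\psi)$.
The action on $Z$ is free, so $I(Y)=Y$. By part (ii), both sides are then free $\bC[q^\pm]$-modules of rank $\dim H^*(Y)$, and the surjection is an isomorphism.
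\end{proof}

\end{document}
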